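\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=22mm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bk}{\mathbf{k}}

\begin{document}
\title{Irrationality of prime $\mQ$-Fano threefolds via key varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an irrationality criterion for quasi-smooth $\mQ$-Fano threefolds that are weighted complete intersections in a key variety and have a quasi-smooth anticanonical section. Such a threefold is irrational if the indices $r_i$ of its singular points satisfy $\sum(r_i-1)\geq 3a_1+a_2+2$, where $a_1$ and $a_2$ are read off from the cohomology of the key variety. The codimension is arbitrary, and the conclusion holds for every quasi-smooth member of the family. It follows that the seven families of codimension four with Type ${\rm II}_2$ projections, whose Sarkisov links were constructed by Takagi, consist of irrational threefolds, and so do all $69$ Pfaffian families of codimension three. The proof rests on an inequality for the quantum cohomology of a threefold moving in a linear system with a $K3$ base locus.
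\end{abstract}

\maketitle
2020\textit{ Mathematics subject classification}: 14J45, 14E08, 14N35

\tableofcontents

\section{\textbf{Introduction}}

\subsection{Background}

We work over $\mC$. A \textit{$\mQ$-Fano $3$-fold} is a projective $3$-fold $X$ with terminal singularities and $-K_X$ ample. It is \textit{prime} if $-K_X$ generates its Weil divisors up to numerical equivalence. Following Mukai \cite{Mu}, examples of high codimension are usually obtained as weighted complete intersections in a larger variety, called a key variety \cite{Al,CD,Tak4}. This paper concerns their rationality.

The usual approach is the Sarkisov program. It gives birational rigidity, and hence irrationality, for the $95$ families of hypersurfaces \cite{CPR,CP}. Rigidity becomes rare as the codimension grows. Among the $69$ Pfaffian families of codimension $3$, the general member is rigid in only three \cite{AO,BZ}. In codimension $4$ a few families are superrigid \cite{O}, while those with a Tom Type I projection have links to other Mori fiber spaces \cite{Ca}. Recently Takagi \cite{Tak5} constructed Sarkisov links for seven families of codimension $4$ with Type ${\rm II}_2$ projections. These links end with singular del Pezzo fibrations of degree $1$, or with weighted complete intersections having five $cA$ points. They show that the $3$-folds are not rigid, and leave their rationality open.

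A different obstruction comes from the Hodge atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which are based on Iritani's blow-up formula \cite{Ir}. We use it in the simple form observed by Cai \cite{Cai}: the even big quantum cohomology of a smooth rational $3$-fold has no local factor of dimension greater than $2$. Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} proved Shokurov's conjecture on conic bundles in this way, by computing the quantum product defined by curves in the fibers. Benedetti, Fay, Gu\'er\'e, Manivel and Perrin \cite{BFGMP} showed that monodromy can replace quantum computations for certain very general $4$-folds. Both the fiberwise product and the use of monodromy reappear below.

For a resolution of a $\mQ$-Fano $3$-fold of high codimension, the quantum cohomology is not known. Our main point is that the key variety forces a large local factor to exist, for a reason that involves only Betti numbers.

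\subsection{Main results}

A \textit{key variety} in this paper is any irreducible affine variety $\fK$ with a $\mC^*$-action for which all the coordinates have positive weight.

\begin{defn}[\textbf{Fano section}]\label{def:section}
Let $f_1,\dots,f_c$ be homogeneous functions on $\fK$ of positive degrees, where $c=\dim\fK-4$. Put $X_{\mA}=\{f_1=\dots=f_c=0\}$ and $X=(X_{\mA}\setminus 0)/\mC^*$. We say that $X$ is \textit{quasi-smooth} if the scheme $X_{\mA}\setminus 0$ is smooth of dimension $4$. We call $X$ a \textit{Fano section} of $\fK$ if moreover it is connected, only finitely many orbits in $X_{\mA}\setminus0$ have nontrivial stabilizers, and $\sO_X(1)\simeq\sO_X(-K_X)$. The \textit{family of $X$} consists of all the quasi-smooth complete intersections in $\fK$ of the same degrees. We consider the following condition.

\vspace{3pt}
\noindent (E) There is a function $f_0$ of degree $1$ such that $X_{\mA}\cap\{f_0=0\}$ is smooth of dimension $3$ outside the vertex.
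\vspace{3pt}

\noindent Under (E), the singular points of $X$ have types $\frac1{r_i}(1,a_i,-a_i)$ (Lemma \ref{lem:X}). We set
\[
\sigma(X):=\sum_i(r_i-1).
\]
\end{defn}

\begin{defn}[\textbf{$n$-model}]\label{def:model}
Let $n\geq2$. Let $\fK^o\subset\fK$ be an invariant open subset which contains the smooth locus and whose complement has codimension at least $n+3$. An \textit{$n$-model} of $\fK$ is a smooth variety $M$ obtained from such a $\fK^o$ by blowing up an invariant ideal cosupported in the singular locus. For any smooth variety $M$, we set
\[
a_j(M):=\dim W_{2j}H^{2j}(M,\mQ),
\]
where $W_{2j}H^{2j}(M,\mQ)$ is the image of the cohomology of a smooth compactification. We say that $M$ is \textit{of Tate type} if this space has Hodge type $(j,j)$ for every $j$.
\end{defn}

An $n$-model always exists by equivariant resolution. If the singular locus of $\fK$ has codimension at least $n+3$, then the smooth locus is an $n$-model for every choice of weights.

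For a smooth projective variety $Y$, let $\beta(Y)$ be the largest dimension of a local factor of its even big quantum cohomology at the generic point (Section \ref{sec:blocks}). For $3$-folds, $\max\{\beta(Y),2\}$ is a birational invariant, and it equals $2$ if $Y$ is rational.

\begin{thm}[\textbf{Irrationality criterion for key varieties}]\label{thm:key}
Let $X$ be a Fano section of a key variety $\fK$ satisfying {\rm(E)}, and let $\rho$ be its Picard number.
\begin{enumerate}
\item If $M$ is a $2$-model of $\fK$ and
\[
\sigma(X)\geq 3a_1(M)+a_2(M)+2,
\]
then every member of the family of $X$ is irrational.
\item More generally, let $M$ be an $n$-model, of Tate type if $n\geq3$. Then every smooth projective $3$-fold $Y$ birational to a member of the family of $X$ satisfies
\begin{equation}\label{eq:main}
n\max\{\beta(Y),2\}\ \geq\ 2n(\rho+1)+(n-1)\sigma(X)-\sum_{0\leq 2j\leq n+2}(n+3-2j)\,a_j(M).
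\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
The inequality \eqref{eq:main} is sharp. A smooth prime Fano $3$-fold of genus $7$, $9$ or $10$ is rational. It is a linear section of a homogeneous variety of dimension $n+2$, where $n=8,4,3$ respectively \cite{Mu}. Let $M$ be the punctured affine cone over this variety. The sum in \eqref{eq:main} is then the total Betti number of the homogeneous variety, namely $16,8,6$. In all three cases both sides of \eqref{eq:main} equal $2n$.
\end{rem}

We apply Theorem \ref{thm:key} to the cone over ${\rm Gr}(2,5)$ and to Takagi's key varieties $\Sigma^{13}_{\mA}$, $\Pi^{14}_{\mA}$ and $\sH^{13}_{\mA}$ \cite{Tak1,Tak2,Tak3}. These are recalled in Subsection \ref{app:eq}, together with a slice $\sH^{12}_{\mA}$ of $\sH^{13}_{\mA}$. Families are numbered as in \cite{GRDB}.

\begin{thm}[\textbf{Irrationality of prime $\mQ$-Fano $3$-folds}]\label{thm:Fano}
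\leavevmode
\begin{enumerate}
\item Every quasi-smooth member of the seven families
\[
\text{Nos. }501,\ 512,\ 550,\ 577,\ 872,\ 878,\ 1766
\]
of \cite{Tak4,Tak5} is irrational. Any smooth projective $3$-fold birational to it has Picard number at least $3$.
\item Let $\fK$ be one of $\Sigma^{13}_{\mA}$, $\Pi^{14}_{\mA}$, $\sH^{13}_{\mA}$, $\sH^{12}_{\mA}$, or its product with an affine space, with any positive weights. Let $X$ be a Fano section of $\fK$ satisfying {\rm(E)}. Assume that $\sigma(X)\geq4$ in the first two cases and $\sigma(X)\geq5$ in the last two. Then every member of the family of $X$ is irrational. The assumption on $\sigma(X)$ holds whenever $h^0(-K_X)\leq2$.
\item Every quasi-smooth member of each of the $69$ families of Pfaffian $\mQ$-Fano $3$-folds of codimension $3$ is irrational.
\end{enumerate}
\end{thm}

In particular, the del Pezzo fibrations and the weighted complete intersections at the ends of the links in \cite[Thm.~1.3]{Tak5} are irrational. None of them is birational to a smooth Fano $3$-fold of Picard number $1$, or to a Mori fiber space over $\mP^1$ with smooth total space. We make no assertion about stable rationality, or about the baskets below the bounds in (2).

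Theorem \ref{thm:key} is deduced from the following statement on smooth varieties. We write $H(Z):=H^{\rm even}(Z,\mC)$ and $b(Z):=\dim H(Z)$.

\begin{thm}[\textbf{Linear systems with a $K3$ base locus}]\label{thm:K3}
Let $n\geq 2$, and let $\sV\to T$ be a smooth projective family of $(n+2)$-dimensional varieties over a smooth connected quasi-projective base. Let $z_1,\dots,z_n$ be sections of a line bundle $\mathcal A$ on $\sV$ whose common zero scheme is isomorphic over $T$ to $S\times T$, where $S$ is a smooth $K3$ surface. Let $V$ be a fiber, let $\Gamma=\pi_1(T)$, and let $Y\supset S$ be a smooth connected $3$-dimensional fiber of
\[
(z_1:\dots:z_n)\colon {\rm Bl}_SV\to\mP^{n-1}.
\]
Assume that $h^{2,0}(Y)=0$ and that $H^2(Y,\mQ)\to H^2(S,\mQ)$ is injective. If $n\geq3$, assume also that $H(V)^\Gamma$ is spanned by classes of types $(p,p)$. Then
\[
n\,\bigl(b(Y)-\beta(Y)\bigr)\leq\dim H(V)^\Gamma .
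\]
\end{thm}

The idea is as follows. By the blow-up formula, $S$ contributes $n-1$ local factors of dimension $24$ to the quantum cohomology of ${\rm Bl}_SV$. When we discard the curves that are not in the fibers over $\mP^{n-1}$, they fall into a single local factor. The remaining factors have a monodromy invariant part of dimension at most $\dim H(V)^\Gamma$. Every local factor of $Y$, with at most one exception, occupies $n$ times its own dimension there. A key variety supplies a family $\sV$ for which $H(V)^\Gamma$ is small.

\vspace{5pt}
\noindent\textbf{Notation.} Cohomology has complex coefficients unless otherwise stated, and curve classes are taken modulo torsion. A class of type $(p,p')$ is said to have \textit{Hodge degree} $p-p'$.

\section{\textbf{Blocks of quantum cohomology}}\label{sec:blocks}

The results of this section are known \cite{Ir,KKPY,Cai}; see also \cite[Sec.~2]{CKPZ}. We put them in the form that we need.

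\subsection{Blocks of an algebra}

Let $A$ be a commutative algebra which is free of finite rank over an integral domain $R\supset\mC$. The \textit{blocks} of $A$ are its local factors after extension of scalars to an algebraic closure of the fraction field of $R$. An injective change of $R$ does not alter their dimensions.

Suppose that $A=\bigoplus_{k\in\mZ}A^{(k)}$ is graded by free $R$-submodules, possibly trivially. Choose a basis $\{\phi_i\}$ of $A^{(0)}$ and indeterminates $y_i$. We call $\sum y_i\phi_i$ the \textit{generic element}, and denote its characteristic polynomial on $A$ by $P_A(t)\in R[y][t]$. Homogeneous elements of nonzero degree are nilpotent, so distinct characters of $A$ differ on $A^{(0)}$. Hence
\begin{equation}\label{eq:charpoly}
P_A(t)=\prod_{B}(t-u_B)^{\dim B},
\end{equation}
where $B$ runs over the blocks and the $u_B$ are pairwise distinct. Having a root of multiplicity at least $m$ is a closed condition on monic polynomials. Therefore, if $A$ has a block of dimension at least $m$, so does its reduction modulo any prime ideal of $R$.

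\subsection{The invariant $\beta$}\label{subsec:beta}

Let $Z$ be a smooth projective variety. Its big quantum product on $H(Z)$ is defined by the genus $0$ Gromov--Witten invariants:
\[
\int_Z(\alpha\star_\tau\alpha')\,\gamma=\sum_{d,m}\frac{Q^d}{m!}\langle\alpha,\alpha',\gamma,\tau,\dots,\tau\rangle^Z_{0,m+3,d}.
\]
Here $d$ runs over the effective curve classes, and $\tau\in H(Z)$ is a formal parameter. We obtain an algebra $QH(Z)$ over the domain $R_Z=\mC[\![Q,\tau]\!]$, completed in the graded sense of \cite[Sec.~2.2]{Ir}. We define $\beta(Z)$ to be the largest dimension of a block of $QH(Z)$.

Let $L$ be an ample class. The dimensions of the blocks do not change under the substitution $Q^d\mapsto Q^{L\cdot d}$, where $Q$ is now a single variable. Indeed, by the divisor axiom, $Q^d$ and the $H^2$-component $\tau_2$ of $\tau$ occur only through $Q^de^{\tau_2\cdot d}$. The substitution is injective on such series, because the finitely many functions $e^{\tau_2\cdot d}$ with a given $L\cdot d$ are linearly independent. By deformation invariance, $\beta$ is thus constant in connected smooth projective families.

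For a $K3$ surface, $\star_\tau$ is the cup product. In fact, the space of $m$-pointed stable maps has virtual dimension $m-1$. So a nonzero invariant has an insertion of degree $0$, and then $d=0$ by the unit axiom.

\subsection{The blow-up formula}

Let $\varphi\colon Z'\to Z$ be the blow-up along a smooth connected subvariety $C$ of codimension $n\geq2$, with exceptional divisor $D$. Let $\tau'$ be the parameter of $Z'$, and put $\bk=\mC(\!(q^{-1/(2n-2)})\!)$. We embed $R_{Z'}$ in $\bk[\![Q,\tau']\!]$, where $Q$ is the Novikov variable of $Z$, by sending the monomial of a class $d$ to $Q^{\varphi_*d}q^{-D\cdot d}$.

\begin{thm}[{\cite[Cor.~1.2 and Thm.~5.18]{Ir}}]\label{thm:Iritani}
There are an invertible formal change of variables $\tau'\mapsto(\tau,\varsigma_1,\dots,\varsigma_{n-1})$ over $\bk[\![Q]\!]$ and an isomorphism of $\bk[\![Q,\tau']\!]$-algebras
\[
(H(Z'),\star_{\tau'})\simeq(H(Z),\star_\tau)\times\prod_{j=1}^{n-1}(H(C),\star_{\varsigma_j})
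\]
which preserves the Euler vector fields. The value $\tau^o$ of $\tau$ at $Q=\tau'=0$ lies in $q^{-1}H^{>0}(Z)[q^{-1}]$.
\end{thm}

The Euler vector field of $Z$ at $\tau=\sum\tau^i\phi_i$ is $c_1(Z)+\sum(1-\frac12\deg\phi_i)\tau^i\phi_i$. Hence, at $Q=\tau'=0$, the first factor is $H(Z)\otimes\bk$ with the cup product, and the component of $c_1(Z')$ in it is nilpotent.

\begin{prop}[{\cite{KKPY,Cai}}]\label{prop:bir}
For smooth projective $3$-folds, $\max\{\beta,2\}$ is a birational invariant. In particular, $\beta(Y)\leq2$ if $Y$ is rational.
\end{prop}

\begin{proof}
By weak factorization \cite{AKMW}, it suffices to consider a blow-up $Z'\to Z$ along a point or a smooth curve $C$. The factors of Theorem \ref{thm:Iritani} coming from $C$ have rank at most $2$. The components of $t=\tau-\tau^o$ are part of a system of formal coordinates over $\bk[\![Q]\!]$. The substitution $f(Q,\tau)\mapsto f(Q,\tau^o+t)$ is injective on $R_Z$, since the result is a power series in $q^{-1},Q,t$ which reduces to $f(Q,t)$ at $q^{-1}=0$. So the blocks of the first factor have the same dimensions as those of $QH(Z)$. This proves the first assertion. The second follows because $QH(\mP^3)$ is semisimple.
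\end{proof}

\section{\textbf{Linear systems with a $K3$ base locus --Proof of Theorem \ref{thm:K3}--}}\label{sec:K3}

\subsection{The invariant quantum algebra}

Let $\varphi\colon W\to V$ be the blow-up along $S$. Then $W\subset V\times\mP^{n-1}$, and the exceptional divisor is $i\colon D=S\times\mP^{n-1}\hookrightarrow W$. Let $h$ be the pull-back of the hyperplane class of $\mP^{n-1}$, so that $h=\varphi^*c_1(\mathcal A)-D$. Let $L$ be the pull-back to $W$ of a relatively ample class on $\sV$.

The varieties $W$ form a smooth projective family $\mathcal W\to T$ in which $D$ is constant. Hence $\Gamma$ acts trivially on $i_*H(D)$, and
\begin{equation}\label{eq:HW}
H(W)^\Gamma=\varphi^*H(V)^\Gamma\oplus\bigoplus_{k=0}^{n-2}i_*\bigl(h^kH(S)\bigr).
\end{equation}
We use two theorems of Deligne \cite[Thm.~4.1.1 and 4.2.6]{De}. The monodromy representation of a smooth projective family is semisimple. Its invariant part is the image of the cohomology of any smooth compactification of the total space. In particular, $H(W)^\Gamma$ is graded by the Hodge degree.

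\begin{lem}\label{lem:onto}
The part of $H(W)^\Gamma$ of Hodge degree $0$ restricts onto $H(Y)$.
\end{lem}

\begin{proof}
Over the open subset of $T\times\mP^{n-1}$ where $\mathcal W\to T\times\mP^{n-1}$ is smooth, the local system with fiber $H^2(Y)$ embeds in the constant system $H^2(S)$. So it is constant, and $H^2(\mathcal W)\to H^2(Y)$ is onto. This map factors through $H^2(W)^\Gamma$. The hard Lefschetz theorem for $L|_Y$ gives surjectivity in the other even degrees. Finally, $H(Y)$ has Hodge degree $0$ since $h^{2,0}(Y)=0$.
\end{proof}

In $QH(W)$ we replace the monomial of a class $d$ by $Q^{L\cdot d}q^{h\cdot d}$, where $Q$ and $q$ are single variables. We also restrict the parameter $\tau$ to the part of $H(W)^\Gamma$ of Hodge degree $0$. The structure constants then lie in
\[
R:=\mC[q][\![Q,\tau]\!].
\]
Indeed, there are finitely many classes $\varphi_*d$ with a given $L\cdot d$. For each of them and each monomial in $\tau$, the dimension axiom determines $D\cdot d$.

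The resulting algebra $H(W)\otimes R$ is graded by the Hodge degree, since the virtual classes are algebraic. By deformation invariance, $\Gamma$ acts on it by $R$-algebra automorphisms. We set
\[
A:=H(W)^\Gamma\otimes R,\qquad A_0:=A/qA,\qquad R_0:=R/qR.
\]
By \eqref{eq:HW}, both algebras have rank $\dim H(V)^\Gamma+24(n-1)$.

\subsection{Restriction to a fiber}

Only classes with $h\cdot d=0$ contribute to the product of $A_0$. By the divisor axiom, $h$ acts on $A_0$ by the cup product. Let $A_Y$ be the algebra $(H(Y)\otimes R_0,\star_{\tau|_Y})$, with Novikov monomials $Q^{L\cdot d}$. By Lemma \ref{lem:onto} and Subsection \ref{subsec:beta}, its blocks have the same dimensions as those of $QH(Y)$.

\begin{prop}\label{prop:fiber}
Restriction is a surjective algebra homomorphism $A_0\to A_Y$. If a block $B$ of $A_0$ maps onto a block $\overline B$ of $A_Y$, then $\dim B\geq n\dim\overline B$.
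\end{prop}

\begin{proof}
The fiber $Y$ is the zero locus of a regular section of the globally generated bundle $\mathcal E=\sO_W(h)^{\oplus(n-1)}$. By \cite{KKP}, the virtual classes for $Y$ of the curve classes mapping to $d$ push forward, in sum, to the virtual class for $(W,d)$ capped with the top Chern class of the bundle with fibers $H^0(C,f^*\mathcal E)$, where $f\colon C\to W$ is a stable map. If $h\cdot d=0$, this bundle is ${\rm ev}_3^*\mathcal E$. Therefore, in $A_0$,
\[
\int_Y(\alpha\star\alpha')|_Y\,\gamma|_Y=\int_W(\alpha\star\alpha')\,h^{n-1}\gamma=\int_Y(\alpha|_Y\star\alpha'|_Y)\,\gamma|_Y .
\]
Together with Lemma \ref{lem:onto}, this proves the first assertion.

Let $\iota\colon Y\to W$ be the inclusion. We have $h^{n-1}\alpha=\iota_*(\alpha|_Y)$, and $\iota_*$ is injective on $H(Y)$ by Lemma \ref{lem:onto} and duality. So $h^{n-1}$ has rank $\dim\overline B$ on $B$. The nilpotent operator $h$ on $B$ thus has at least $\dim\overline B$ Jordan blocks of size $n$.
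\end{proof}

\subsection{The blocks coming from $S$}

Put $\bR=\bk[\![Q,\tau]\!]\supset R$. We apply Theorem \ref{thm:Iritani} to $W\to V$. We send the Novikov monomial of a class $d$ on $V$ to $Q^{L\cdot d}q^{\mathcal A\cdot d}$, and restrict the parameter of $W$ as above. Since $h=\varphi^*c_1(\mathcal A)-D$, this gives a decomposition of our algebra
\begin{equation}\label{eq:dec}
H(W)\otimes\bR=B_V\times B_1\times\dots\times B_{n-1},
\end{equation}
where each $B_j$ is $H(S)\otimes\bR$ with the cup product. A bar will denote reduction at $Q=\tau=0$. The $n$ factors $\overline B_V,\overline B_1,\dots,\overline B_{n-1}$ are local with residue field $\bk$, and $c_1:=c_1(W)$ is nilpotent on $\overline B_V$.

Let $\omega\neq0$ be a holomorphic $2$-form on $S$, and put $m_k:=i_*(h^k\omega)$. The class $m_{n-1}$ is the push-forward of $\omega$ through $S\subset Y\subset W$. It vanishes since $H^{3,1}(Y)=0$. Hence $m_0,\dots,m_{n-2}$ form a basis of the part $J^{(2)}$ of Hodge degree $2$ of $J:=i_*H(D)\otimes\bk$.

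\begin{lem}\label{lem:closed}
The eigenvalues of $c_1$ on $\overline B_1,\dots,\overline B_{n-1}$ are nonzero and distinct. Each $\overline B_j$ is contained in $J$ and meets $J^{(2)}$ in a line.
\end{lem}

\begin{proof}
At $Q=0$, only the multiples of the class $\ell$ of a line in a fiber of $D\to S$ contribute. All the quantum corrections therefore lie in $J$. So $c_1\star$ preserves $J$ and is nilpotent modulo $J$, and its generalized eigenspaces for nonzero eigenvalues lie in $J$.

Modulo classes from $S$, we have $D|_D=-h$ and $c_1|_D=(n-1)h$. Divisor classes on $S$ annihilate $\omega$. Since $c_1\cdot\ell=n-1$, comparing degrees gives
\[
c_1\star m_k=(n-1)m_{k+1}\quad(k<n-2),\qquad c_1\star m_{n-2}=\kappa\,q\,m_0
\]
for some $\kappa\in\mC$. The space of $2$-pointed stable maps of class $\ell$ is $S\times\overline M_{0,2}(\mP^{n-1},1)$, which is smooth of the expected dimension $2n$. We have $m_{n-2}|_D=-h^{n-1}\omega$, and two distinct points of $\mP^{n-1}$ lie on a unique line. Hence
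\[
\bigl\langle m_{n-2},\,i_*(h^{n-2}\overline\omega)\bigr\rangle^W_{0,2,\ell}=\int_S\omega\wedge\overline\omega\neq0,
\]
where $\overline\omega$ is the complex conjugate of $\omega$. By the divisor axiom, $\kappa\neq0$.

The characteristic polynomial of $c_1\star$ on $J^{(2)}$ is $t^{n-1}-\kappa(n-1)^{n-2}q$, which has $n-1$ distinct nonzero roots. Each of the $n$ local factors carries a single eigenvalue of $c_1$, and $\overline B_V$ carries $0$. So the $\overline B_j$ are exactly the generalized eigenspaces for these roots.
\end{proof}

\begin{prop}\label{prop:big}
The algebra $A_0$ has a block of dimension at least $24(n-1)$.
\end{prop}

\begin{proof}
Let $e_j$ be the unit of $B_j$. By Lemma \ref{lem:closed}, its reduction is a polynomial in $c_1$. Idempotents lift uniquely over the complete local ring $\bR$. Hence $e_j$ is fixed by $\Gamma$, and also by the $\mC^*$-action defining the Hodge degree.

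Let $\pi$ be the projection of the semisimple module $H(W)$ onto $H(W)^\Gamma$. It belongs to the image of $\mC[\Gamma]$, so it commutes with $e_j\star$. Thus $(1-\pi)\circ(e_j\star)$ is an idempotent endomorphism of a free $\bR$-module. It vanishes at $Q=\tau=0$, because $\overline B_j\subset J$ and $\Gamma$ acts trivially on $J$. So it is zero, and $B_j\subset A\otimes\bR$. Consequently $B_1,\dots,B_{n-1}$ give blocks of $A$ of dimension $24$. If $n=2$, the assertion follows by reduction modulo $q$.

Assume that $n\geq3$. By the hypothesis on $H(V)^\Gamma$ and \eqref{eq:HW}, the part $A^{(2)}$ of Hodge degree $2$ has the basis $m_0,\dots,m_{n-2}$. Let $P'(t)\in R[y][t]$ be the characteristic polynomial of the generic element on $A^{(2)}$. By Lemma \ref{lem:closed}, each $e_j$ has rank one on $A^{(2)}\otimes\bR$. Hence $P'(t)=\prod_j(t-u_{B_j})$, and $(P')^{24}$ divides $P_A$ by \eqref{eq:charpoly}. Since $P'$ is monic, this divisibility holds in $R[y][t]$, and so it persists modulo $q$.

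On $A_0^{(2)}$, the operator $h$ sends $m_k$ to $m_{k+1}$, so it is a single nilpotent Jordan block. The generic element commutes with $h$, and therefore has a single eigenvalue $u$ on $A_0^{(2)}$. Thus $(t-u)^{24(n-1)}$ divides $P_{A_0}$, and we conclude by \eqref{eq:charpoly}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:K3}}]
Let $B$ be the block of Proposition \ref{prop:big}. The other blocks of $A_0$ have total dimension at most $\dim H(V)^\Gamma$. The image of $B$ in $A_Y$ is zero or a single block. The remaining blocks of $A_Y$ have total dimension at least $b(Y)-\beta(Y)$, and they are the images of distinct blocks of $A_0$ other than $B$. Now the inequality follows from Proposition \ref{prop:fiber}.
\end{proof}

\section{\textbf{Extensions in a key variety --Proof of Theorem \ref{thm:key}--}}\label{sec:key}

We fix $X$, $f_0,\dots,f_c$ and an $n$-model $M\to\fK^o$ as in Theorem \ref{thm:key}, and put $S_0:=X\cap\{f_0=0\}$. We will use twice that a variety is smooth at every point where a complete intersection in it is smooth of the expected dimension.

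\subsection{The $3$-fold and its $K3$ surface}

\begin{lem}\label{lem:X}
Every singular point of $X$ lies on $S_0$ and has type $\frac1r(1,a,-a)$ with $\gcd(a,r)=1$, where $f_0$ is the first orbifold coordinate. Let $Y_0\to X$ be the resolution given at each such point by Lemma \ref{lem:toric}~{\rm(1)}, and let $S$ be the strict transform of $S_0$. Then $S$ is a $K3$ surface, $h^{2,0}(Y_0)=0$, the map $H^2(Y_0,\mQ)\to H^2(S,\mQ)$ is injective, and
\begin{equation}\label{eq:bY}
b(Y_0)=2(\rho+1)+2\sigma(X).
\end{equation}
\end{lem}

\begin{proof}
An orbit with stabilizer $\mu_r\neq1$ lies in $\{f_0=0\}$, since $f_0$ has degree $1$. By (E), $f_0$ is a coordinate on a slice to the orbit. The group $\mu_r$ acts freely on the punctured slice, so its weights $(1,a,a')$ are prime to $r$. By adjunction $K_{S_0}\sim0$, and so $a'\equiv-a$ modulo $r$. Hence $X$ is a $\mQ$-Fano $3$-fold, and $H^k(\sO_X)=0$ for $k>0$. It follows that $h^{2,0}(Y_0)=0$, that $S_0$ is connected, and that $H^1(\sO_{S_0})=0$. So the minimal resolution $S$ of $S_0$ is a $K3$ surface.

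As $X\setminus S_0$ is a smooth affine $3$-fold, we have $H^2_c(X\setminus S_0,\mQ)=0$. Thus $H^2(X,\mQ)$ injects into $H^2(S_0,\mQ)$. The $\sigma(X)$ exceptional divisors of $Y_0\to X$ restrict to the $\sigma(X)$ exceptional curves of $S\to S_0$. This gives the injectivity. Finally $b_2(Y_0)=\rho+\sigma(X)$, which gives \eqref{eq:bY}.
\end{proof}

\subsection{Construction of the family}\label{subsec:family}

We add variables $z_1,\dots,z_n$ of weight $1$. Let $T_n$ be the vector space of tuples $g=(g_0,\dots,g_c)$, where $g_i$ is a homogeneous element of degree $\deg f_i$ in the ideal $(z_1,\dots,z_n)$ of $\mC[\fK\times\mA^n]$. Put
\[
V_g:=\bigl(\{f_0+g_0=\dots=f_c+g_c=0\}\setminus0\bigr)/\mC^*,
\]
where the zero locus is taken in $\fK\times\mA^n$. For every $g$ we have $V_g\cap\{z_1=\dots=z_n=0\}=S_0$.

\vspace{3pt}
\noindent\textit{Along $S_0$.} The cone over $V_g$ has dimension at least $n+3$ at every point. By (E), it is smooth of this dimension along the punctured cone over $S_0$, and $\fK$ is smooth there as well. Every component of $V_g$ meets the connected set $S_0$, along which $V_g$ is normal. So $V_g$ is irreducible of dimension $n+2$.

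At a singular point $p$ of $S_0$, choose eigenfunctions $x,y$ on $\fK$ which give orbifold coordinates of $S_0$. Then $z_1,\dots,z_n,x,y$ are orbifold coordinates of $V_g$ at $p$ for all $g$ simultaneously, and the singularity has type $\frac1r(1^n,a,-a)$.

\vspace{3pt}
\noindent\textit{Outside $S_0$.} Each $g_i$ may contain any monomial in $z_1,\dots,z_n$ of the right degree. So a point with $z\neq0$ imposes $c+1$ independent affine conditions on $g$. The total space of the family $V_g\setminus S_0$ is therefore an affine space bundle over $(\fK\times(\mA^n\setminus0))/\mC^*$. The part of this quotient lying over $\fK\setminus\fK^o$ has dimension at most
\[
(\dim\fK-n-3)+(n-1)=c.
\]
Hence $V_g$ lies over $\fK^o$ for $g$ in a dense open subset $T\subset T_n$.

\vspace{3pt}
\noindent\textit{Resolution.} In the family over $T$, we blow up the pull-back of the ideal defining $M\to\fK^o$. Its cosupport is disjoint from $S_0\times T$. We obtain a projective family $\sV'\to T$. The complement $\mathcal U$ of $S_0\times T$ in $\sV'$ is open in an affine space bundle over the smooth variety
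\[
P_n:=(M\times(\mA^n\setminus0))/\mC^*.
\]
Next we blow up, along each $\{p\}\times T$, the monomial ideal in $z_1,\dots,z_n,x,y$ given by Lemma \ref{lem:toric}~(2). The result is a smooth variety $\sV$. After shrinking $T$, the morphism $\sV\to T$ is smooth and projective, and its fiber over $g$ is birational to $V_g$.

The ratios $z_i/z_j$ have order zero along all the exceptional divisors. So the strict transforms of the divisors $\{z_i=0\}$ are defined by sections of one line bundle. By Lemma \ref{lem:toric}, their common zero scheme is $S\times T$.

\vspace{3pt}
\noindent\textit{The fiber $Y$.} Fix a general $g\in T$, and let $V$, $V'$, $U$ be the fibers of $\sV$, $\sV'$, $\mathcal U$. The $3$-fold $X_g:=V_g\cap\{z_2=\dots=z_n=0\}$ is a general member of the family over $T_1$. This family contains $X$, which corresponds to $(-z_1,0,\dots,0)$. Hence $X_g$ is quasi-smooth, and it lies over the smooth locus of $\fK$.

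The fiber $Y$ of ${\rm Bl}_SV\to\mP^{n-1}$ over $(1:0:\dots:0)$ is thus the resolution of $X_g$ given by Lemma \ref{lem:toric}~(1). Over the quasi-smooth locus of $T_1$, these resolutions form a smooth projective family containing the constant surface $S$. So $Y$ has the properties of $Y_0$ listed in Lemma \ref{lem:X}, and $\beta(Y)=\beta(Y_0)$.

\subsection{The invariant cohomology}

\begin{prop}\label{prop:inv}
For $\Gamma=\pi_1(T)$, we have
\[
\dim H(V)^\Gamma\leq(n+1)\sigma(X)+\sum_{0\leq2j\leq n+2}(n+3-2j)\,a_j(M).
\]
If $M$ is of Tate type, then $H(V)^\Gamma$ is spanned by classes of types $(p,p)$.
\end{prop}

\begin{proof}
Let $F_p$ be the fiber of $V\to V'$ over a singular point $p$. Since $V'$ has only isolated quotient singularities, we have exact sequences of $\Gamma$-modules
\[
0\to H^k(V')\to H^k(V)\to\bigoplus_pH^k(F_p)\qquad(k>0).
\]
By Lemma \ref{lem:toric}~(2), the last terms have total dimension $(n+1)\sigma(X)$. It remains to bound $H(V')^\Gamma$. We write $a_j=a_j(M)$, with $a_j=0$ for $j<0$.

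Let $2j\leq n+2$. The kernel of $H^{2j}(V')\to H^{2j}(U)$ is a quotient of $H_{2(n+2-j)}(S_0)$. It is zero unless $n=j=2$, and in that case it is spanned by $[S_0]$. By Deligne's theorem, an invariant class comes from a smooth compactification of $\sV$. Its restriction to $U$ therefore lies in the image of $W_{2j}H^{2j}(\mathcal U)$, which is a quotient of $W_{2j}H^{2j}(P_n)$.

The divisor $\{z_n=0\}$ of $P_n$ is $P_{n-1}$, and its complement is $M\times\mA^{n-1}$. By the Gysin sequence and induction,
\[
a_j(P_n)\leq a_j+a_{j-1}+\dots+a_{j-n+1}.
\]
If $n=j=2$, the term $a_0=1$ is absent from this sum, and it accounts for $[S_0]$. So in all cases
\[
\dim H^{2j}(V')^\Gamma\leq a_0+a_1+\dots+a_j\qquad(2j\leq n+2).
\]
By Poincar\'e duality and semisimplicity, $H^{2(n+2-j)}(V')^\Gamma$ is dual to $H^{2j}(V')^\Gamma$. Summing over all degrees, $a_j$ is counted $n+3-2j$ times. If $M$ is of Tate type, all the spaces used in these bounds have types $(p,p)$, which proves the last assertion.
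\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:key}}]
By Subsection \ref{subsec:family} and Proposition \ref{prop:inv}, Theorem \ref{thm:K3} applies to $\sV$ and $Y$. It gives
\[
n\beta(Y_0)\geq n\,b(Y_0)-\dim H(V)^\Gamma.
\]
Substituting \eqref{eq:bY} and Proposition \ref{prop:inv}, we obtain \eqref{eq:main} for $Y_0$.

The family of $X$ is parametrized by an open subset of a vector space, over which the punctured cones form a smooth family. The fixed locus of each $\mu_r\neq1$ is smooth over this connected base, and is proper over it modulo $\mC^*$. Hence the singular points form a finite \'etale cover of the base, with locally constant types. \'Etale locally on the base we may choose orbifold coordinates and resolve simultaneously by Lemma \ref{lem:toric}~(1). By Subsection \ref{subsec:beta} and Proposition \ref{prop:bir}, the number $\max\{\beta,2\}$ is therefore the same for all smooth projective models of all members. This proves (2).

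For $n=2$, the right-hand side of \eqref{eq:main} is at least $\sigma(X)+3-3a_1(M)-a_2(M)$, since $\rho\geq1$. Under the assumption of (1) this is at least $5$. So $\beta\geq3$, and (1) follows from Proposition \ref{prop:bir}.
\end{proof}

\section{\textbf{Prime $\mQ$-Fano $3$-folds of codimensions three and four --Proof of Theorem \ref{thm:Fano}--}}\label{sec:Fano}

\subsection{Cohomology of the key varieties}

\begin{prop}\label{prop:aj}
The smooth locus $M$ of each of the following varieties is a $2$-model with $a_1(M)=0$. Moreover,
\[
a_2(M)\leq2\ \text{ for }\ \Pi^{14}_{\mA},\ \Sigma^{13}_{\mA},\qquad
a_2(M)\leq3\ \text{ for }\ \sH^{13}_{\mA},\ \sH^{12}_{\mA}.
\]
The same holds for their products with affine spaces.
\end{prop}

The last assertion is clear from the others. For these we use the notation of Subsection \ref{app:eq} and the following facts about a smooth variety $M$.

\vspace{3pt}
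\noindent(a) Let $Z\subset M$ be closed of codimension at least $2$. Suppose that $M\setminus Z$ is an iterated affine space bundle over an open subset of an affine space. Then $a_j(M\setminus Z)=0$ for $j>0$. By the localization sequence, $a_1(M)=0$, and $W_4H^4(M)$ is spanned by the classes of the components of $Z$ of codimension $2$.

\vspace{3pt}
\noindent(b) Suppose that a subvariety of codimension $2$ of an affine space has an inverse image of codimension $2$ under a morphism from $M$. Pulling back its class, we see that a combination with positive coefficients of the components of the inverse image is zero in $H^4(M)$.

\vspace{3pt}
\noindent(c) If $M'\times\mC^*$ is open in $M$, then $a_j(M')\leq a_j(M)$.

\vspace{3pt}
The singular loci of $\Sigma^{13}_{\mA}$ and $\Pi^{14}_{\mA}$ have codimension at least $5$ by \cite[Prop.~2.14]{Tak1} and \cite[Prop.~6.1]{Tak2}; see also \cite[Sec.~2.6]{Tak4}. For $\sH^{13}_{\mA}$ we check this below.

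\subsubsection{\textbf{\textup{The variety $\Pi^{14}_{\mA}$}}}

Let $E_k\subset\mA^8$ be the locus where $\mathsf M$ has corank $k$, so that $E=E_1\cup E_2\cup E_3$. The corank is the degree of the greatest common divisor of $\phi_0,\phi_1,\phi_2$. The cokernel of $\mathsf M$ is the direct image of the structure sheaf of
\[
\{\phi_0=\phi_1=\phi_2=0\}\subset\mA^8\times\mA^1_\xi .
\]
This scheme is finite over $\mA^8$, and it is isomorphic to $\mA^6$, as we may solve for $t_2,u_1,u_2$. Over the complement of $E_2\cup E_3$ it embeds in $\mA^8$. Hence $E$ is irreducible of dimension $6$, its open subset $E_1$ is smooth, and the minors $D_{ijk}$ generate the ideal of $E$ along $E_1$.

A point of $E_2$ is given by a monic quadratic polynomial, which determines $\phi_0$, and by two scalars, which determine $\phi_1$ and $\phi_2$. So $E_2$ is irreducible of dimension $4$. Finally $E_3=\{\phi_1=\phi_2=0\}$ has dimension $2$.

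Let $Z\subset\Pi^{14}_{\mA}$ be the inverse image of $E$. By ($\Pi3$), its complement is $\{F=0\}\setminus(E\times\mA^7)$. On this set the seven minors other than $D_{246}$ have no common zero, since $F=D_{246}$ at such a zero. So the complement of $Z$ is an $\mA^6$-bundle over an open subset of $\mA^8$.

A small birational projective morphism is an isomorphism over the smooth locus of its target. By ($\Pi3$), the fiber over any nonzero point of $E\times\mA^7$ contains a point at infinity. Hence $Z$ maps into the singular locus of $\{F=0\}$. We count the components of $Z$ of dimension $12$.

\begin{itemize}
\item Over a point of $E_1$, the differentials of the eight minors span the conormal plane. So $dF=0$ imposes two independent linear conditions on their eight coefficients, one of which is $1$. The singular locus of $\{F=0\}$ over $E_1$ is thus an $\mA^5$-bundle over an open subset of $E_1$. By ($\Pi1$), each fiber of $Z$ over it lies in a line. This part of $Z$ has dimension at most $12$, with at most one component of dimension $12$.
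\item The variety $E_2\times\mA^7$ is irreducible of dimension $11$. Each fiber of $Z$ over it lies in a plane by ($\Pi1$), and in a conic of that plane by ($\Pi2$). This part has dimension at most $12$, with at most two components of dimension $12$.
\item By ($\Pi2$), the part over $E_3$ has dimension at most $2+7+1=10$.
\end{itemize}

Therefore $Z$ has codimension at least $2$, with at most three components of codimension $2$. By (a), and by (b) applied to $E$, we obtain $a_1=0$ and $a_2\leq2$.

\subsubsection{\textbf{\textup{The variety $\Sigma^{13}_{\mA}$}}}

We first consider $\Sigma^{14}_{\mA}$. Put $v=\mathsf Sp+p_4t$. On $\{p\neq0\}$, the equations $p\cdot q=0$ and $p\cdot v=0$ are independent linear conditions on $(q,\mathsf S,t)$. They define a vector bundle of total dimension $14$ over $\{(p,p_4)\mid p\neq0\}$. The other equations express $r$ and $u$ as regular functions of the remaining coordinates. So $\Sigma^{14}_{\mA}\cap\{p\neq0\}$ is isomorphic to this bundle.

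Next let $p=0$, and put $w=q\times t$. The part with $w=0$ is the hypersurface $up_4+r^2+q\cdot\mathsf S^\dagger q=0$ in an irreducible variety of dimension $13$, and it is irreducible of dimension $12$. If $w\neq0$, then $p_4=0$ and $rw=q\times\mathsf Sw$. The last equation determines $r$, and its scalar product with $t$ gives $w\cdot\mathsf Sw=0$. So this part embeds in an irreducible variety of dimension $6+5+1=12$, with coordinates $(q,t)$, $\mathsf S$ and $u$.

By (a), the smooth locus of $\Sigma^{14}_{\mA}$ has $a_1=0$ and $a_2\leq2$. The scaling $(\mathsf S,t,r,u)\mapsto(\lambda\mathsf S,\lambda t,\lambda r,\lambda^2u)$ identifies $\{s_{33}\neq0\}$ with $\Sigma^{13}_{\mA}\times\mC^*$. We conclude by (c).

\subsubsection{\textbf{\textup{The varieties $\sH^{13}_{\mA}$ and $\sH^{12}_{\mA}$}}}

On $\{u_1\neq0\}$ we may solve for $x_1,u_2,u_3$, so this open set is $\mC^*\times\mA^{12}$. On $\{x_1\neq0\}$ we may eliminate $u_1$, and locally take the entries of $N=P(x_1)$ as four of the coordinates. The five equations
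\[
u_2x_2=N(x_3),\qquad u_3x_3=N(x_2),\qquad u_2u_3=-\det N
\]
are the Pl\"ucker relations of ${\rm Gr}(2,5)$. So this open set is locally the product of a smooth $6$-fold and the cone over ${\rm Gr}(2,5)$, and it is singular in codimension $7$. By symmetry, it remains to consider the locus where all $x_i$ and $u_i$ vanish, which has dimension $8$. Hence the singular locus of $\sH^{13}_{\mA}$ has codimension at least $5$.

Where $x_1,x_2,x_3$ are all nonzero, the six equations $u_ix_i=P(x_j,x_k)$ are linear of rank $4$ in $(u,P)$, as one sees by taking each $x_i$ to be a basis vector. So this open set is a vector bundle of rank $7$ over $(\mC^2\setminus0)^3$.

The locus $\{x_1=0\}$ splits as follows.
\begin{itemize}
\item If $x_2,x_3\neq0$, then $u_2=u_3=0$ and $P(x_2,x_3)=0$. This gives an irreducible set $Z_1$ of dimension $11$.
\item If $x_2=0$ and $x_3\neq0$, then $u_3=0$ and $u_1u_2=-\det P(x_3)$. This gives an irreducible set $Z_{12}$ of dimension $11$. We define $Z_{13}$ similarly.
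\item If $x_2=x_3=0$, then at most one $u_i$ is nonzero, and the dimension is $9$.
\end{itemize}
By (a), we have $a_1=0$, and $W_4H^4$ is spanned by the classes of the closures of the three $Z_i$ and the three $Z_{ij}$. By (b) applied to $\{x_i=0\}$, the class of $Z_i$ is a combination of those of the $Z_{ij}$. Hence $a_2\leq3$.

The scaling $(u,P)\mapsto(\lambda u,\lambda P)$ identifies $\sH^{12}_{\mA}\times\mC^*$ with an open subset of $\sH^{13}_{\mA}$. By (c), this completes the proof of Proposition \ref{prop:aj}. \qed

\subsection{Codimension four}

The irrationality in Theorem \ref{thm:Fano}~(2) follows from Theorem \ref{thm:key}~(1) and Proposition \ref{prop:aj}. For the last assertion of (2), we use Reid's Riemann--Roch formula \cite[Sec.~10]{R}:
\[
h^0(-K_X)=\frac12(-K_X)^3+3-\sum_i\frac{b_i(r_i-b_i)}{2r_i},
\]
with integers $0<b_i<r_i$. Each term of the sum is at most $r_i/8\leq(r_i-1)/4$. Hence $\sigma(X)>12-4h^0(-K_X)$, and $\sigma(X)\geq5$ if $h^0(-K_X)\leq2$.

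We prove (1). By the main theorem of \cite{Tak4}, a general member of each of the seven families is a prime Fano section of $\Pi^{14}_{\mA}$ or $\Pi^{14}_{\mA}\times\mA^1$, and its general anticanonical divisor is quasi-smooth. So (E) holds. The indices of the singular points are as follows \cite{GRDB,Tak4}, where exponents denote repetition.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|c|c|c|c|}
\hline
\text{No.}&501&512&550&872&577&878&1766\\ \hline
r_i&2,3^4,8&3^3,5,7&2,3^3,4,6&3^5,5&2,3^3,5^2&3^4,4^2&2^2,3^5\\ \hline
\sigma&16&16&15&14&15&14&12\\ \hline
\end{array}
\]
Let $Y$ be a smooth projective model of any quasi-smooth member. By Proposition \ref{prop:aj}, the right-hand side of \eqref{eq:main} for $n=2$ is at least $8+12-5-2=13$. So $\beta(Y)\geq7$, and $Y$ is irrational. Since $\beta(Y)\leq b(Y)=2\rho(Y)+2$, we also obtain $\rho(Y)\geq3$.

\subsection{Codimension three}

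A member $X$ of one of the $69$ families is defined in a $6$-dimensional weighted projective space by the $4\times4$ Pfaffians of a skew $5\times5$ matrix $(g_{ij})$ of forms of positive degree. We recall two properties of Alt{\i}nok's list \cite{Al,ABR}. Every basket in it is nonempty. Each family arises from a family of quasi-smooth $K3$ surfaces of codimension $3$ by adding a variable of weight $1$, so that a general member satisfies (E).

Let $G\subset\mA^{10}$ be the affine cone over ${\rm Gr}(2,5)$, and give the Pl\"ucker coordinate $m_{ij}$ the weight $\deg g_{ij}$. Then $X$ is the Fano section of $\fK=G\times\mA^7$ defined by the ten functions $m_{ij}-g_{ij}$. The singular locus of $\fK$ has codimension $7$, so $M=(G\setminus0)\times\mA^7$ is a $4$-model.

By the Gysin sequence, $\bigoplus_jW_{2j}H^{2j}(M)$ is the quotient of the cohomology ring of ${\rm Gr}(2,5)$ by the hyperplane class. The even Betti numbers of ${\rm Gr}(2,5)$ are $1,1,2,2,2,1,1$. Hence $M$ is of Tate type, $a_0=a_2=1$, and the other $a_j$ vanish. The inequality \eqref{eq:main} with $n=4$ gives
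\[
4\max\{\beta(Y),2\}\geq16+3\sigma(X)-7-3\geq9
\]
for a smooth projective model $Y$ of any quasi-smooth member. Thus $\beta(Y)\geq3$, and $Y$ is irrational. This completes the proof of Theorem \ref{thm:Fano}. \qed

\section*{\textbf{Appendix}}
\renewcommand{\thethm}{A.\arabic{thm}}
\renewcommand{\thesubsection}{A.\arabic{subsection}}
\setcounter{thm}{0}
\setcounter{subsection}{0}

\subsection{Equations of the key varieties}\label{app:eq}

Each of the following varieties is irreducible, of the dimension shown by its superscript. Sign conventions for the coordinates play no role in our arguments.

\vspace{5pt}
\noindent\textbf{The varieties $\Sigma^{14}_{\mA}$ and $\Sigma^{13}_{\mA}$} \cite{Tak1}.
The coordinates are vectors $p,q,t\in\mC^3$, scalars $p_4,r,u$, and a symmetric $3\times3$ matrix $\mathsf S=(s_{ij})$ with adjugate $\mathsf S^\dagger$. The equations of $\Sigma^{14}_{\mA}$ are
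\begin{gather*}
p\cdot q=0,\qquad p\cdot(\mathsf Sp+p_4t)=0,\qquad rp+q\times(\mathsf Sp+p_4t)=0,\\
up=r\,(q\times t)-q\times\mathsf S(q\times t),\qquad up_4+r^2+q\cdot\mathsf S^\dagger q=0.
\end{gather*}
The variety $\Sigma^{13}_{\mA}$ is the slice $\{s_{33}=1\}$.

\vspace{5pt}
\noindent\textbf{The varieties $\sH^{13}_{\mA}$ and $\sH^{12}_{\mA}$} \cite{Tak3}.
The coordinates are vectors $x_1,x_2,x_3\in\mC^2$, scalars $u_1,u_2,u_3$, and a tensor $P=(p_{ijk})\in\mC^2\otimes\mC^2\otimes\mC^2$. Contracting the $i$-th factor with $x_i$ by the standard skew form gives matrices $P(x_i)$ and vectors $P(x_j,x_k)$. The equations of $\sH^{13}_{\mA}$ are
\[
u_ix_i=P(x_j,x_k),\qquad u_ju_k=-\det P(x_i)\qquad(\{i,j,k\}=\{1,2,3\}).
\]
We denote the slice $\{p_{111}=1\}$ by $\sH^{12}_{\mA}$.

\vspace{5pt}
\noindent\textbf{The variety $\Pi^{14}_{\mA}$} \cite{Tak2,Tak5}.
It lies in $\mA^8\times\mA^7\times\mA^3$. The first factor has the coordinates $p_1,\dots,p_4,u_1,u_2,t_1,t_2$, the second has seven coordinates $t_{ijk}$, and the third has the coordinates $s=(s_1,s_2,s_3)$. The equations are $F_1,\dots,F_9$ of \cite[A.1]{Tak5}, with the homogenizing variable set to $1$. Put
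\[
\phi_0=\xi^3+t_1\xi-t_2,\qquad\phi_1=u_1-p_1\xi-p_2\xi^2,\qquad\phi_2=u_2-p_3\xi-p_4\xi^2 .
\]
Let $\mathsf M$ be the $3\times6$ matrix whose columns are the coefficients of $\xi^k\phi_1$ and $\xi^k\phi_2$ modulo $\phi_0$, for $k=0,1,2$. Up to column operations, this is the matrix $\mathsf M$ of \cite[Sec.~3.2]{Tak5}. Its ideal of maximal minors is generated by the eight minors $D_{ijk}$ listed there. Let $E\subset\mA^8$ be their zero locus. We use only the following properties. The first two are read off from the equations, and the third is \cite[Lem.~3.1, Lem.~3.2 and Prop.~3.3]{Tak5} with its proof, stated for affine cones.

\begin{itemize}
\item[($\Pi1$)] The equations $F_1,\dots,F_6$ are affine linear in $s$, with coefficient matrix $\mathsf M$.
\item[($\Pi2$)] The equations $F_7,F_8,F_9$ have degree $2$ in $s$. Their leading forms
\[
s_1s_3-s_2^2,\qquad s_2s_3+t_1s_1s_2-t_2s_1^2,\qquad s_3^2+t_1s_2^2-t_2s_1s_2
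\]
have finitely many common zeros in $\mP^2$ for all $t_1,t_2$.
\item[($\Pi3$)] Let $F=D_{246}+\sum\widetilde t_{ijk}D_{ijk}$, where the sum is over the other seven minors, and the $\widetilde t_{ijk}$ are fiber coordinates of $\mA^8\times\mA^7\to\mA^8$ as in \cite[Sec.~3.2]{Tak5}. The hypersurface $\{F=0\}$ is normal. Away from the origin, the closure of $\Pi^{14}_{\mA}$ in $\mA^8\times\mA^7\times\mP^3$ maps onto it by a small birational morphism. This morphism is an isomorphism outside $E\times\mA^7$, and it maps the divisor at infinity onto $E\times\mA^7$.
\end{itemize}

\subsection{Lemma for toric resolutions}

\begin{lem}\label{lem:toric}
Let $r\geq2$ and $\gcd(a,r)=1$.
\begin{enumerate}
\item The quotient $\mC^3/\mu_r$ of type $\frac1r(1,a,-a)$, with coordinates $z,x,y$, has a projective toric resolution $Y_p$ which is an isomorphism outside the origin and has $r-1$ exceptional divisors. The strict transform $S_p$ of $\{z=0\}$ is the minimal resolution of the $A_{r-1}$-singularity, and the exceptional divisors cut out its $r-1$ exceptional curves.
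\item The quotient $\mC^{n+2}/\mu_r$ of type $\frac1r(1^n,a,-a)$, with coordinates $z_1,\dots,z_n,x,y$, has a toric resolution $V_p$ which is the blow-up of a monomial ideal cosupported at the origin and is symmetric in the $z_i$. The strict transforms of $\{z_2=0\},\dots,\{z_n=0\}$ meet transversally in $Y_p$, and that of $\{z_1=0\}$ cuts out $S_p$ on $Y_p$. The cohomology of the fiber $F_p$ over the origin has only types $(k,k)$, and its total dimension is $1+(n+1)(r-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We take the economic resolution \cite[(5.7)]{R}. It is a composition of $r-1$ weighted blow-ups of points. The toric surface $S_p$ resolves the $A_{r-1}$-singularity, and each exceptional divisor cuts out at most one curve on it. Any resolution of this singularity has at least $r-1$ exceptional curves, so the assertion follows. The fan of $Y_p$ comes from a triangulation of a triangle with $r-1$ interior vertices. Hence $Y_p$ has $2r-1$ torus fixed points, of which $r$ lie on $S_p$.

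(2) By the quotient construction \cite[Ch.~14]{CLS}, $Y_p$ is a GIT quotient of the affine space with coordinates $z,x,y,e_1,\dots,e_{r-1}$ by a torus acting freely on the semistable locus. The $e_i$ define the exceptional divisors. We replace $z$ by $n$ coordinates $z_1,\dots,z_n$ of the same weight, and define $V_p$ to be the quotient for the same character. Semistability and stabilizers depend only on the set of weights of the nonzero coordinates. So the action on the semistable locus is again free, and $V_p$ is smooth and projective over the affine quotient.

As for $Y_p$, setting $e_i=1$ identifies the invariant monomials with the $\mu_r$-invariant monomials in $z_1,\dots,z_n,x,y$. So the affine quotient is $\mC^{n+2}/\mu_r$. The open set $\{e_1\cdots e_{r-1}\neq0\}$ of $V_p$ is $(\mC^{n+2}\setminus0)/\mu_r$. Its complement maps to the origin, since every nonconstant invariant monomial is divisible by each $e_i$. The target is $\mQ$-factorial, so there is a relatively ample exceptional divisor. Hence $V_p$ is the blow-up of a monomial ideal cosupported at the origin. The assertions on the strict transforms are clear from the construction.

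Each of the $r$ fixed points of $Y_p$ on $S_p$ gives one fixed point of $V_p$, and each of the other $r-1$ gives $n$. Choose a general one-parameter subgroup of the torus contracting $\mC^{n+2}/\mu_r$ to the origin. The Bia{\l}ynicki-Birula decomposition then paves $F_p$ by affine spaces, one for each fixed point. Their number is $r+n(r-1)=1+(n+1)(r-1)$.
\end{proof}

\begin{thebibliography}{BFGMP}

\bibitem[AO]{AO} H.~Abban and T.~Okada, \textit{Birationally rigid Pfaffian Fano $3$-folds}, Algebr. Geom. \textbf{5} (2018); arXiv:1508.02974.

\bibitem[AKMW]{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki and J.~W{\l}odarczyk, \textit{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[Al]{Al} S.~Alt{\i}nok, \textit{Graded rings corresponding to polarised $K3$ surfaces and $\mQ$-Fano $3$-folds}, Ph.D. thesis, University of Warwick, 1998.

\bibitem[ABR]{ABR} S.~Alt{\i}nok, G.~Brown and M.~Reid, \textit{Fano $3$-folds, $K3$ surfaces and graded rings}, Contemp. Math. \textbf{314} (2002).

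\bibitem[BFGMP]{BFGMP} V.~Benedetti, A.~Fay, J.~Gu\'er\'e, L.~Manivel and N.~Perrin, \textit{An atomic criterion for irrationality without quantum computations}, arXiv:2607.26718.

\bibitem[BZ]{BZ} G.~Brown and F.~Zucconi, \textit{Graded rings of rank $2$ Sarkisov links}, Nagoya Math. J. \textbf{197} (2010).

\bibitem[Cai]{Cai} J.~Cai, \textit{The quartic threefold is symplectically irrational}, preprint, 2026.

\bibitem[Ca]{Ca} L.~Campo, \textit{Sarkisov links for index $1$ Fano $3$-folds in codimension $4$}, Math. Nachr. \textbf{296} (2023).

\bibitem[CKPZ]{CKPZ} L.~F.~Cavenaghi, L.~Katzarkov, D.~Pomerleano and Z.~Zhang, \textit{An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.

\bibitem[CP]{CP} I.~Cheltsov and J.~Park, \textit{Birationally rigid Fano threefold hypersurfaces}, Mem. Amer. Math. Soc. \textbf{246} (2017).

\bibitem[CPR]{CPR} A.~Corti, A.~Pukhlikov and M.~Reid, \textit{Fano $3$-fold hypersurfaces}, in Explicit birational geometry of $3$-folds, Cambridge Univ. Press, 2000.

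\bibitem[CD]{CD} S.~Coughlan and T.~Ducat, \textit{Constructing Fano $3$-folds from cluster varieties of rank $2$}, Compos. Math. \textbf{156} (2020).

\bibitem[CLS]{CLS} D.~Cox, J.~Little and H.~Schenck, \textit{Toric varieties}, Grad. Stud. Math. \textbf{124}, Amer. Math. Soc., 2011.

\bibitem[De]{De} P.~Deligne, \textit{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[GRDB]{GRDB} G.~Brown, A.~Kasprzyk et al., \textit{Graded Ring Database}, \texttt{www.grdb.co.uk}.

\bibitem[Ir]{Ir} H.~Iritani, \textit{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu, \textit{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[KKP]{KKP} B.~Kim, A.~Kresch and T.~Pantev, \textit{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra \textbf{179} (2003).

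\bibitem[Mu]{Mu} S.~Mukai, \textit{Biregular classification of Fano $3$-folds and Fano manifolds of coindex $3$}, Proc. Nat. Acad. Sci. U.S.A. \textbf{86} (1989).

\bibitem[O]{O} T.~Okada, \textit{Birationally superrigid Fano $3$-folds of codimension $4$}, Algebra Number Theory \textbf{14} (2020).

\bibitem[R]{R} M.~Reid, \textit{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. \textbf{46}, Part 1 (1987).

\bibitem[Tak1]{Tak1} H.~Takagi, \textit{Key varieties for prime $\mQ$-Fano threefolds related with $\mP^2\times\mP^2$-fibrations. Part I}, arXiv:2103.11086.

\bibitem[Tak2]{Tak2} H.~Takagi, \textit{Key varieties for prime $\mQ$-Fano threefolds related with $\mP^2\times\mP^2$-fibrations. Part II}, arXiv:2111.14328.

\bibitem[Tak3]{Tak3} H.~Takagi, \textit{Key varieties for prime $\mQ$-Fano threefolds defined by Jordan algebras of cubic forms. Part I}, preprint, 2024.

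\bibitem[Tak4]{Tak4} H.~Takagi, \textit{Constructing prime $\mQ$-Fano threefolds of codimension four via key varieties related with $\mP^2\times\mP^2$-fibrations}, arXiv:2407.06200.

\bibitem[Tak5]{Tak5} H.~Takagi, \textit{Key variety construction of Sarkisov links for prime $\mQ$-Fano threefolds of codimension four associated to Type ${\rm II}_2$ projections}, arXiv:2604.12698.

\end{thebibliography}
\end{document}
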